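\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Bir}{\operatorname{Bir}}
\newcommand{\Min}{\operatorname{Min}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{d}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bN}{\mathbf{N}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\begin{document}

\title{Hyperbolic elements of Cremona groups of arbitrary rank}
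\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a birational transformation of a variety $X$ of any dimension in characteristic zero. Assume that $f$ preserves no fibration and is not pseudo-regularizable. We show that the degrees of its iterates grow purely exponentially. If moreover $\lambda_1^2>\lambda_2$ holds for $f$ and $f^{-1}$, we show that $f$ is a loxodromic WPD element for an action of $\Bir(X)$ on a hyperbolic space. Every subgroup containing $f$ is then virtually cyclic or acylindrically hyperbolic, and a power of $f$ generates a free normal subgroup. The proofs use a Hilbert metric on a cone of rational curves and a boundedness theorem for rationally connected pairs.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a projective variety of dimension $d\geq 2$ over an algebraically closed field $k$ of characteristic zero, and let $\Bir(X)$ be its group of birational transformations. For surfaces, the Hodge index theorem provides an action of $\Bir(X)$ on a hyperbolic space. Serge Cantat and St\'ephane Lamy used it to prove that the plane Cremona group is not simple \cite{CL}. Their method applies to every loxodromic element with the weak proper discontinuity property (WPD), see \cite{DGO,Lon,CGL}.

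In higher dimension, normal subgroups and free product decompositions have been obtained from special Sarkisov links \cite{BLZ,Zik}, and the tame automorphism group of $\mathbb A^3$ acts on a hyperbolic complex \cite{LP}. These constructions do not tell us, from the dynamics of a given transformation, whether it behaves hyperbolically. The goal of this article is to give such a criterion.

Our starting point is the action of $\Bir(X)$ on the $\mathrm{CAT}(0)$ cube complex $\mathcal C^0(X)$ of Anne Lonjou and Christian Urech \cite{LU}. Its loxodromic elements are the transformations that are not \emph{pseudo-regularizable}, that is, not conjugate to an automorphism in codimension one of some variety, complete or not. This complex contains cubes of every dimension and is far from hyperbolic. We will see that it nevertheless detects hyperbolic behaviour.

A transformation $f$ is \emph{primitive} if it permutes the fibers of no dominant rational map $X\dashrightarrow Y$ with $0<\dim Y<d$. Given an ample divisor $H$, put $\deg_p(f)=(f^*H)^p\cdot H^{d-p}$, computed on a resolution of $f$, and $\deg=\deg_1$. The \emph{dynamical degrees} $\lambda_p(f)=\lim\deg_p(f^n)^{1/n}$ always satisfy $\lambda_1^2\geq\lambda_2$. Our main result is the following.

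\begin{theorem}\label{thm:main}
Let $f\in\Bir(X)$ be primitive and not pseudo-regularizable. Assume that
\begin{equation}\label{eq:gap}
\lambda_1(f)^2>\lambda_2(f)\quad\text{and}\quad\lambda_1(f^{-1})^2>\lambda_2(f^{-1}).
\end{equation}
Then $\Bir(X)$ acts by isometries on a Gromov hyperbolic space in such a way that $f$ is loxodromic and WPD.
\end{theorem}

Examples exist in every dimension, and neither of the first two assumptions can be removed (see Section~\ref{sec:remarks}). Let us describe a consequence, and then the results that hold without \eqref{eq:gap}.

\subsection{Subgroups and normal subgroups}
The assumptions concern a single element. The conclusion therefore passes to all groups containing it, however small they are.

\begin{corollary}\label{cor:main}
Let $f$ be as in Theorem~\ref{thm:main} and let $G\subset\Bir(X)$ be a subgroup containing $f$. Then $G$ is virtually cyclic or acylindrically hyperbolic, and the normal closure in $G$ of some positive power of $f$ is a free group. In particular, $G$ is not simple.
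\end{corollary}

\subsection{Degree growth and conjugation}
If $f\in\Bir(\PP^d)$ is not pseudo-regularizable, then $\deg(f^n)$ grows at least linearly \cite{LU}. In the other direction, Fei Hu proved that $\deg(f^n)=O(n^{2d-2}\lambda_1(f)^n)$ for every $f$ \cite{Hu}, and Nguyen-Bac Dang and Charles Favre showed that there is no polynomial factor when $\lambda_1^2>\lambda_2$ \cite{DF}. The next theorem makes no assumption on the dynamical degrees.

\begin{theorem}\label{thm:growth}
Let $f\in\Bir(X)$ be primitive and not pseudo-regularizable. Then $\lambda_1(f)>1$ and the following holds, with implied constants depending only on $f$ and $H$.
\begin{enumerate}
\item We have $\deg(f^n)\asymp\lambda_1(f)^n$ for $n\geq0$.
\item For every $g\in\Bir(X)$ there are $s>0$ and $j\in\Z$ such that $\deg(f^ng)\asymp s\deg(f^{n+j})$ for all $n\in\Z$.
\item For every $R$ there is an $R'$ such that, whenever $\deg(g^{-1}fg)\leq R$, we have $\deg(f^ng)\leq R'$ for some $n\in\Z$.
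\end{enumerate}
\end{theorem}

Part (1) proves the degree growth conjecture of Joseph Silverman \cite[Conjecture~2]{Sil} for these transformations. For surfaces, bounds on conjugating maps as in (3) go back to J\'er\'emy Blanc and Serge Cantat \cite{BC}.

\subsection{The space of rational curves}
Under our assumptions $X$ is rationally connected. Positive combinations of covering families of rational curves then form a cone, and its Hilbert metric gives a geodesic space $\HH(X)$ on which $\Bir(X)$ acts by isometries. Both theorems are deduced from the following one.

\begin{theorem}\label{thm:min}
Let $f\in\Bir(X)$ be primitive and not pseudo-regularizable. For every $C$, the set
\[
\Min_C(f)=\{\alpha\in\HH(X)\mid\dist(\alpha,f\alpha)\leq C\}
\]
is contained in a bounded neighborhood of an orbit of $f$.
\end{theorem}

The main step is to approximate every point of $\Min_C(f)$ by a projective model of bounded degree. For this we prove Theorem~\ref{thm:bounded}, which builds on the work of Caucher Birkar \cite{Bir1,Bir2}. If $\Min_C(f)$ were too large, these models would produce too many field automorphisms commuting with $f$. The passage from there to Theorem~\ref{thm:main} is inspired by the contraction of axes in Outer space \cite{AK} and in Hilbert geometries \cite{Isl}.

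\subsection*{Organization of the paper}
Section~\ref{sec:prelim} fixes notation and states the main results that we quote. The space $\HH(X)$ is constructed in Section~\ref{sec:space}. Section~\ref{sec:bounded} contains the boundedness theorem and involves no dynamics. We prove Theorem~\ref{thm:min} in Section~\ref{sec:min} and the other results in Section~\ref{sec:hyp}. Examples and open questions close the article.

\section{Preliminaries}\label{sec:prelim}

We refer to \cite{Laz} for positivity and multiplier ideals, to \cite{Kol} for rational curves, and to \cite{BCHM} for the minimal model program. We write $a\lesssim b$ if $a\leq cb$ for a constant $c$, and $a\asymp b$ if $a\lesssim b\lesssim a$.

\subsection{Valuations and b-divisors}
Let $K=k(X)$. A \emph{model} is a normal projective variety with function field $K$. Let $\V$ be the set of divisorial valuations of $K$, normalized to have value group $\Z$. For a model $W$ we denote by $\D(W)\subset\V$ the set of its prime divisors and by $A_W$ the log discrepancy. Any two sets $\D(W)$ differ by finitely many elements. The group $\Bir(X)$ acts on $\V$ by $(gv)(a)=v(g^*a)$. More generally, so do the automorphisms of $K$ that preserve $k$ as a set. We call these \emph{semilinear transformations}.

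A \emph{b-divisor} is a formal sum $\mathbf D=\sum_v\mathbf D(v)\,v$ whose trace $\mathbf D_W=\sum_{v\in\D(W)}\mathbf D(v)\,v$ on each model is finite. It is \emph{pseudo-effective} if its traces on smooth models are. The canonical b-divisor is denoted by $\bK$. We identify an $\mathbb R$-Cartier divisor $E$ on a model with the \emph{Cartier} b-divisor $\sum_v v(E)\,v$. A \emph{nef divisor} is a nef divisor on some model. For instance, the polar divisor $D_a=\sum_v\max(0,-v(a))\,v$ of $a\in K^*$ is nef.

We write $D\preceq D'$ if $D'-D$ is pseudo-effective. For $D$ nef and $L$ nef and big, Siu's inequality reads
\begin{equation}\label{eq:siu}
D\preceq d\,\frac{D\cdot L^{d-1}}{L^d}\,L .
\end{equation}

A smooth model $W$ with a very ample divisor $H$ is \emph{$r$-bounded} if $H^d\leq r$. For given $d$ and $r$ these form a bounded family. We freely use that bounded families of varieties and ideals can be resolved within bounded families. If $E$ is an effective $\Q$-divisor on $W$ of degree $\deg E=E\cdot H^{d-1}$, then $(\deg E)H-E$ is semiample and $v(E)\leq A_W(v)\deg E$ for all $v$.

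\subsection{Birational transformations}
A transformation $f$ is primitive if and only if $f^*$ maps no subfield of transcendence degree strictly between $0$ and $d$ into itself. Equivalently, $a,f^*a,\dots,(f^{d-1})^*a$ are algebraically independent for every $a\in K\setminus k$.

Write $\D=\D(X)$. All but finitely many orbits of $f$ in $\V$ are contained in $\D$ or disjoint from it. Each of the two ends of an infinite orbit is eventually inside $\D$ or eventually outside. We call the orbit \emph{full} if both ends are inside, and a \emph{half-orbit} if exactly one is. This does not depend on the model, and there are finitely many half-orbits.

If there is no half-orbit, the cardinality of $\D\triangle f^n\D$ is bounded. If there is one, it is at least $n$, on every model. By \cite[Proposition~4.17]{LU}, it follows that \emph{$f$ is not pseudo-regularizable if and only if it has a half-orbit}.

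A non-uniruled variety has a model on which all birational transformations are pseudo-automorphisms \cite[Section~4]{PS}, and $\Bir(X)$ preserves the maximal rationally connected fibration. In the theorems of the introduction, $X$ is therefore rationally connected, and we may assume it to be smooth.

\subsection{Fano varieties and fibrations}
Let $Y\to Z$ be a contraction. A valuation $v$ is \emph{horizontal} if it is trivial on $k(Z)$. Otherwise $v|_{k(Z)}=e_vu$ for an integer $e_v\geq1$ and a divisorial valuation $u$, and we say that $v$ lies \emph{over} $u$.

\begin{theorem}[Birkar]\label{thm:birkar}
Given $d$ and $\epsilon>0$, there are $m\in\mathbb N$ and rational numbers $\eta,\delta\in(0,1)$ such that the following holds in dimension at most $d$.
\begin{enumerate}
\item Let $F$ be a Fano variety and $(F,B)$ an $\epsilon$-lc pair with $K_F+B\sim_\Q0$. Then $-mK_F$ is very ample of bounded degree, and $(F,B+\eta E)$ is klt for every effective $E\sim_\Q-K_F$ \cite[Theorems~1.1 and 1.8]{Bir1}.
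\item Let $(Y,B)$ be an $\epsilon$-lc pair with log discrepancy function $\varphi$, and let $Y\to Z$ be a contraction over which $K_Y+B\sim_\Q0$ and $B$ is big. Then $\psi(u):=\min_{v\text{ over }u}\varphi(v)/e_v$ is at least $\delta$ for all $u$ \cite[Theorem~1.1]{Bir2}.
\end{enumerate}
\end{theorem}

In (2), the canonical bundle formula \cite{Amb} says that $K_Y+B$ is $\Q$-linearly equivalent to the pullback of $\bK_Z+\sum_u(1-\psi(u))\,u+M$, where $M$ is a nef divisor. It remains valid when $B\geq0$ and $(Y,B)$ is klt only over the generic point of $Z$. If $Z$ is a curve, $K_Y+B$ is then the pullback of a divisor of degree at least $-2$.

\subsection{Contracting isometries}
Let a group $G$ act by isometries on a geodesic metric space. An element $f$ is \emph{loxodromic} if its orbits are quasi-geodesics. It is \emph{WPD} if for every point $x$ and every $R$ there is an $n$ such that only finitely many elements of $G$ move both $x$ and $f^nx$ by at most $R$. A subset is \emph{strongly contracting} if the nearest point projections to it of balls disjoint from it have uniformly bounded diameter.

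\begin{theorem}[{\cite[Theorem~H]{BBF}}]\label{thm:bbf}
If $f\in G$ is loxodromic and WPD and has a strongly contracting orbit, then $G$ acts on a quasi-tree with $f$ loxodromic and WPD.
\end{theorem}

Corollary~\ref{cor:main} follows from Theorem~\ref{thm:main} by \cite[Theorem~1.2]{Osi} and \cite[Theorem~8.7]{DGO}.

\section{The space of rational curves}\label{sec:space}

\subsection{Construction}
A \emph{curve} of $K$ is the geometric generic member of a covering family of rational curves. In other words, it is a $k$-embedding $K\to\kappa(z)$ whose image is not contained in $\kappa$, where $\kappa$ is algebraically closed of finite transcendence degree over $k$. The order of vanishing at a point of $\PP^1_\kappa$ restricts on $K$ to zero or to $ev$, with $e\geq1$ and $v\in\V$. For a curve $\alpha$, let $\alpha(v)$ be the sum of the integers $e$ obtained in this way for a given $v$.

We denote by $\mathcal C(K)$ the cone of finite nonnegative combinations of curves. For $\alpha\in\mathcal C(K)$ we put
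\[
\mathbf D\cdot\alpha=\sum_v\mathbf D(v)\,\alpha(v).
\]
The sum is finite, because only finitely many $v\notin\D(X)$ satisfy $\alpha(v)>0$. For a Cartier b-divisor it is the usual intersection number. The group $\Bir(X)$ acts on $\mathcal C(K)$, with $(g\alpha)(gv)=\alpha(v)$ and $D\cdot g\alpha=g^*D\cdot\alpha$.

\begin{lemma}\label{lem:free}
Let $\alpha$ be a curve. Then $\bK\cdot\alpha\leq-2$, and $\mathbf D\cdot\alpha\geq0$ if $\mathbf D$ is pseudo-effective. Moreover, $\sum_v\alpha(v)\ord_v(\omega)\leq0$ for every nonzero rational $p$-form $\omega$.
\end{lemma}

\begin{proof}
Choose a smooth model $Y$ on which all $v$ with $\alpha(v)>0$ are divisors. Then $\mathbf D\cdot\alpha=\mathbf D_Y\cdot\alpha$, and $\alpha$ is a free rational curve on $Y_\kappa$. This gives the first two claims. The last sum is the degree of the line subbundle spanned by $\omega$ in the pullback of $\Omega^p_Y$, and the dual of this pullback is globally generated.
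\end{proof}

The next lemma is a quantitative form of an argument of Jean-Pierre Jouanolou \cite{Jou}. Its bound does not involve the multiplicities of the zeros and poles.

\begin{lemma}\label{lem:jou}
Let $S\subset\V$, and let $a_0,\dots,a_d\in K^*$ be multiplicatively independent modulo $k^*$, with $v(a_i)=0$ for all $v\notin S$. There is a $b\in K\setminus k$ such that $D_b\cdot\alpha\leq\sum_{v\in S}\alpha(v)$ for all $\alpha\in\mathcal C(K)$.
\end{lemma}

\begin{proof}
The forms $\omega_i=da_i/a_i$ are linearly dependent over $K$. Their residues show that they are independent over $k$. After renumbering, we have $\omega_0=b_1\omega_1+\dots+b_p\omega_p$ with $\omega=\omega_1\wedge\dots\wedge\omega_p\neq0$ and $b:=b_1\notin k$. Both $\omega$ and $b\omega=\omega_0\wedge\omega_2\wedge\dots\wedge\omega_p$ have at most simple poles, all of them in $S$. Hence $\ord_v(\omega)\geq D_b(v)-\mathbf 1_S(v)$, and we apply Lemma~\ref{lem:free}.
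\end{proof}

\subsection{The metric}
Let $X$ be smooth and rationally connected, with an ample divisor $H$. For a nef divisor $D$ put $\deg D=D\cdot H^{d-1}$. We write $\alpha\leq\beta$ if $D\cdot\alpha\leq D\cdot\beta$ for all nef $D$. By \eqref{eq:siu}, $D\cdot\alpha\lesssim(\deg D)(H\cdot\alpha)$. We call $\alpha$ \emph{big} if, conversely, $D\cdot\alpha\geq c\deg D$ for some $c>0$ and all nef $D$.

Fix a curve $\ell$ whose family connects two general points. It is big. Indeed, the usual bound for the multiplicity of a divisor at a general point gives $L^d\leq(L\cdot\ell)^d$ for all nef $L$. With $L=tD+H$ we get $dt\deg D\leq(tD\cdot\ell+H\cdot\ell)^d$ for all $t>0$. Thus
\begin{equation}\label{eq:ell}
D\cdot\ell\asymp\deg D,\qquad H\cdot g\ell\asymp\deg(g),\qquad\alpha\lesssim(H\cdot\alpha)\,\ell .
\end{equation}

For big $\alpha,\beta$ put $m(\alpha,\beta)=\min\{c\mid\alpha\leq c\beta\}$ and
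\[
\dist(\alpha,\beta)=\log m(\alpha,\beta)+\log m(\beta,\alpha).
\]
This is the Hilbert pseudo-metric of a cone of positive functions. The associated metric space is $\HH(X)$. As in any such cone, the segment $[\alpha,\beta]$ of nonnegative combinations of $\alpha$ and $\beta$ is a geodesic. The group $\Bir(X)$ acts by isometries, and
\[
\dist(\ell,g\ell)=\log\deg(g)+\log\deg(g^{-1})+O(1).
\]

For big $\alpha$, the number $\vol^*(\alpha)=\sup\{D^d\mid D\text{ nef},\ D\cdot\alpha\leq1\}$ is finite, positive and invariant under $\Bir(X)$. Hence $m(g\alpha,\alpha)\geq1$ for all $g$, and
\begin{equation}\label{eq:displ}
\dist(\alpha,g\alpha)\leq C\quad\text{implies}\quad e^{-C}\alpha\leq g\alpha\leq e^C\alpha .
\end{equation}
In particular, a segment with endpoints in $\Min_C(g)$ lies in $\Min_{2C}(g)$.

\begin{lemma}\label{lem:max}
For every big $\alpha$ there is an ample $\Q$-divisor $L$ on a smooth model such that $D\preceq2^{d+1}\frac{D\cdot\alpha}{L\cdot\alpha}L$ for all nef $D$.
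\end{lemma}

\begin{proof}
Choose $L$ such that, after rescaling, $L\cdot\alpha=1$ and $2L^d\geq\vol^*(\alpha)$. If $D\cdot\alpha=1$, then $d\,D\cdot L^{d-1}\leq(D+L)^d\leq2^{d+1}L^d$. Now use \eqref{eq:siu}.
\end{proof}

\section{A boundedness theorem}\label{sec:bounded}

\begin{theorem}\label{thm:bounded}
Given $d\geq0$, $0<\epsilon\leq1/2$ and $C>0$, there is an $r$ with the following property. Let $K$ be a function field of dimension $d$, and let $\bB=\sum b_vv$ be a finite sum with $b_v\in\Q\cap[0,1-\epsilon]$. Assume that
\begin{enumerate}
\item $\bK+\bB$ is pseudo-effective;
\item there are finitely many curves $\beta$ with $(\bK+\bB)\cdot\beta<C$ such that no element of $K\setminus k$ is constant on all of them.
\end{enumerate}
Then for every $\alpha\in\mathcal C(K)$ and every $\tau>(\bK+\bB)\cdot\alpha$ there is an $r$-bounded model $W$ with
\[
\deg\bB_W\leq r\qquad\text{and}\qquad\sum_{v\notin\D(W)}A_W(v)\,\alpha(v)\leq r\tau .
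\]
\end{theorem}

We climb a tower of Fano fibrations, as in the proof that rationally connected Calabi--Yau pairs are bounded in codimension one \cite{BDS,Bir2}. The additional work lies in the second inequality.

\begin{proof}
We use induction on $d$, the case $d=0$ being empty. In this proof ``bounded'', $\lesssim$ and the letter $c$ refer to constants depending only on $d,\epsilon,C$. The numbers $m,\eta,\delta$ are those of Theorem~\ref{thm:birkar}.

\smallskip
\emph{Step 1: a fibration.}
Choose a smooth model $Y$ on which the support of $\bB$ consists of disjoint smooth divisors. Adding to $\bB$ a small multiple of a general hyperplane section preserves the assumptions. So we may assume that $\bB_Y$ is big and $(Y,\bB_Y)$ is terminal.

Let $t\leq1$ be minimal such that $K_Y+t\bB_Y$, and hence $\bK+t\bB$, is pseudo-effective. Intersecting with one of the curves $\beta$ gives $0\leq-2(1-t)+tC$, so $t\geq2/(C+2)$. The number $t$ is rational by \cite{BCHM}. We may therefore replace $\bB$ by $t\bB$ and assume that $K_Y+\bB_Y$ is not big.

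By \cite{BCHM}, the pair has a good minimal model $(Y_1,B_1)$. The nef divisor $P=K_{Y_1}+B_1$ defines a contraction $Y_1\to Z$ with $p:=\dim Z<d$, and we also regard $P$ as a divisor on $Z$. If $\varphi\geq\epsilon$ is the log discrepancy function of $(Y_1,B_1)$, then
\[
\bK+\bB=P+\bN,\qquad\bN(v)=\varphi(v)-1+b_v\geq0 .
\]
In particular $\bN\cdot\alpha<\tau$.

\smallskip
\emph{Step 2: the base.}
Let $\psi\geq\delta$ be as in Theorem~\ref{thm:birkar}(2), and put $x(u)=\min_{v\text{ over }u}\bN(v)/e_v$. Then $\psi-1\leq x\leq\psi$. Choose a smooth model $Z'$ of $Z$ on which $P$ and the moduli divisor $M$ are defined and on which the discriminant has simple normal crossings and disjoint positive components. Then $\psi\geq1+\delta$ outside $\D(Z')$.

Let $A$ be a small ample $\Q$-divisor on $Z'$. Choose a general effective $M'\sim_\Q M+A$ whose coefficients are so small that $u(M')\leq\delta\psi(u)/4$ for all $u$. Define the finite sum
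\[
\bB_Z=\sum_{u\in\D(Z')}\Bigl(u(M')+\min\{1-\psi(u)+x(u),\,1-\delta/2\}\Bigr)u .
\]
Its coefficients lie in $[0,1-\delta/2]$. The canonical bundle formula gives $\bK_Z+\bB_Z\sim_\Q P+A+\bN_Z$, where $\bN_Z(u)$ equals $\min\{x(u),\psi(u)-\delta/2\}$ on $\D(Z')$ and $\psi(u)-1-u(M')$ elsewhere. In both cases
\[
\tfrac\delta4\,x(u)\leq\bN_Z(u)\leq x(u).
\]

The image $\gamma_Z$ of $\gamma\in\mathcal C(K)$ satisfies $\gamma_Z(u)=\sum_{v\text{ over }u}e_v\gamma(v)$. Hence $(\bK_Z+\bB_Z)\cdot\gamma_Z\leq(\bK+\bB+A)\cdot\gamma$. If $A$ is small enough, the induction hypothesis applies with the same $C$ and $\tau$. We obtain a bounded model $(V,G)$ of $Z$ such that
\begin{equation}\label{eq:base}
\deg P_V+\sum_{u\in\D(V)}x(u)\deg u\lesssim1,\qquad\sum_vy(v)\alpha(v)\lesssim\tau .
\end{equation}
Here $y(v)=e_vA_V(u)$ if $v$ lies over some $u\notin\D(V)$, and $y(v)=0$ otherwise. If $p=0$, then $V$ is a point and $G=0$.

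\smallskip
\emph{Step 3: a model over $V$.}
Take a smooth model $\tilde Y$ dominating $Y$ and $V$. The general fiber of $(\tilde Y,\bB_{\tilde Y})\to V$ has a good minimal model, so there is a good minimal model $(Y_2,B_2)$ over $V$ by \cite[Theorem~2.12]{HX}. The divisor $Q=K_{Y_2}+B_2$ comes from a model $Z_2$ of $Z$ dominating $V$, and it is nef over $V$. The generic fibers of $Y_1$ and $Y_2$ are isomorphic in codimension one, so $Y_2$ is of Fano type over $Z_2$.

We replace $Y_2$ by its anticanonical model over $Z_2$. This does not change $Q$, the pair remains $\epsilon$-lc, and $B_2$ is still the trace of $\bB$. Theorem~\ref{thm:birkar}(1) now applies to the general and the geometric generic fiber $(F,B_F)$.

The difference $Q-P$ is the pullback of a Cartier b-divisor of $k(Z)$. Its coefficient at $u\in\D(V)$ is $x(u)$, because $\bK+\bB-Q$ is effective and vanishes on the divisors of $Y_2$ over $u$. By \eqref{eq:base}, the trace of $Q$ on $V$ has bounded degree. The negativity lemma then gives a bounded integer $c_0\geq1$ such that $c_0G-Q$ is $\Q$-linearly equivalent to an effective divisor. We put
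\[
\Lambda=-K_{Y_2}+2c_0G=B_2+2c_0G-Q .
\]
This is an integral $\Q$-Cartier divisor on $Y_2$, with $G\preceq\Lambda$ and $Q\preceq\Lambda$.

\smallskip
\emph{Step 4: every nef and big $D\preceq\Lambda$ satisfies $D^d\lesssim1$.}
Replacing $D$ by $D/2$, we may assume that $\Lambda-D$ is effective. Put $s_i=D^{d-i}\cdot G^i$. Restricting to $F$ gives $s_p\lesssim1$.

Suppose $p\geq1$. Let $T\subset V$ be the intersection of $p-1$ general members of $|G|$, and let $(Y_T,B_T)$ be its preimage in $(Y_2,B_2)$. Both $K_{Y_T}+B_T$ and $K_{Y_T}+\Lambda$ are pullbacks of divisors on $T$ of degree at most $c$. Assume that $\Lambda|_{Y_T}-qF\sim_\Q E\geq0$. The pair $(Y_T,(1-\eta)B_T+\eta E)$ is klt on the general fiber, and its log canonical divisor comes from a divisor of degree at most $c-\eta q$. This degree is at least $-2$, so $q\lesssim1$.

Thus $D-qF$ is not big on $Y_T$ for some bounded $q$, and Siu's criterion yields $s_{p-1}\lesssim s_p$. Since the sequence $(s_i)$ is log-concave, $s_0\lesssim1$.

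\smallskip
\emph{Step 5: a bounded model.}
On a log resolution of $(Y_2,B_2)$, let $\Delta$ be the horizontal positive part of the crepant pullback of $(1+\eta)B_2$. This is a klt boundary, and its log canonical model $(Y_3,\Delta_3)$ over $V$ has general fiber $F$. Put $\Theta=K_{Y_3}+\Delta_3+(2d+1)G$. By the bound on lengths of extremal rays, $\Theta-G$ is nef. We have $\Theta|_F\sim_\Q-\eta K_F$, and the negativity lemma gives
\[
\Theta\preceq-\eta K_{Y_2}+(1+\eta)Q+(2d+1)G\preceq c\Lambda .
\]

Every subvariety $U$ through a general point satisfies $\Theta^{\dim U}\cdot U\geq(\eta/m)^d$. By \cite[Theorem~3.1]{EKL}, the Seshadri constant of $\Theta$ at a very general point is bounded away from zero. Nadel vanishing shows that $|K_{Y_2}+n\Lambda|$ is birational for some bounded $n$.

By Step 4, the sum of $G$ and the moving part of this system has bounded volume. Resolving the resulting model, we obtain a bounded model $(W,H)$ with $H\preceq c\Lambda$, together with a morphism $W\to V$ in a bounded family.

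To bound $\deg\bB_W$, take a smooth model dominating $Y$ and $W$, with the trace of $\bB$ as boundary, and let $(Y_4,B_4)$ be its minimal model over $W$. Put $D=K_{Y_4}+B_4+(2d+1)H$. As above, $D-H$ is nef, and taking the trace on $Y_2$ gives $D\preceq c\Lambda$. Therefore
\[
\deg\bigl(K_W+\bB_W+(2d+1)H\bigr)=D\cdot H^{d-1}\leq D^d\lesssim1 .
\]
It follows that $\bB_W$, $\bN_W$ and $P_W$ have bounded degree.

\smallskip
\emph{Step 6: comparison of log discrepancies.}
If $v$ is horizontal, $\varphi(v)$ is its log discrepancy for $(F,B_F)$. Since $(F,(1+\eta)B_F)$ is klt, we have $A_F(v)\lesssim\varphi(v)$. The birational map between $F$ and the generic fiber of $W$ lies in a bounded family, so comparing on a common resolution gives $A_W(v)\lesssim A_F(v)$. Thus $\varphi\geq\delta'A_W$ on horizontal valuations, for some $\delta'\leq1$ bounded away from zero.

For arbitrary $v$ we have
\[
\varphi(v)=A_W(v)-v(\bB_W)+v(\bN_W)+\bigl(v(P_W)-v(P)\bigr).
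\]
The last term is the order of vanishing of the base $\Q$-ideal of $P$ on $W$. Fix an integer $n$. For each of these three $\Q$-ideals $\mathfrak a$, the multiplier ideal $\mathcal J(\mathfrak a^n)$ is generated in degree $\lesssim n$ by Nadel vanishing, and
\[
nv(\mathfrak a)-A_W(v)\leq v(\mathcal J(\mathfrak a^n))\leq nv(\mathfrak a).
\]
Replacing each $v(\mathfrak a)$ by $v(\mathcal J(\mathfrak a^n))/n$ defines a function $\varphi_n$ with $|\varphi-\varphi_n|\leq3A_W/n$.

Let $(W_n,\sum E_i)$ be a log resolution of the three multiplier ideals, chosen in a bounded family depending on $n$. Let $a_n\colon\V\to\Z_{\geq0}$ be the log discrepancy function of this reduced pair. Then
\begin{equation}\label{eq:snc}
\chi(v)=a_n(v)+\sum_iv(E_i)\,\chi(E_i)\qquad\text{for }\chi=A_W\text{ and }\chi=\varphi_n .
\end{equation}

Take $n\geq12/\delta'$, bounded. The vertical $E_i$ map into a hypersurface $S\subset V$ of bounded degree, and all $\chi(E_i)$ are bounded. So \eqref{eq:snc} gives $\varphi(v)\geq\frac{\delta'}2A_W(v)-c\,v(S)$. If $v$ lies over $u$, then $v(S)\lesssim e_vA_V(u)$. This last number is $y(v)$ if $u\notin\D(V)$, and it is $e_v\leq\varphi(v)/\delta$ otherwise. Since $\varphi\leq1+\bN$, there is a bounded $R$ such that
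\begin{equation}\label{eq:R}
A_W(v)\leq R\,(1+\bN(v)+y(v))\qquad\text{for all }v\in\V .
\end{equation}

\smallskip
\emph{Step 7: conclusion.}
Now take $n\geq24R/\epsilon$, bounded. Call $v$ \emph{special} if $A_W(v)\leq2R$ and $\varphi(v)<1+\epsilon/4$. For such a $v$ we have $\varphi_n(v)<1+\epsilon/2$. Every $E_i$ containing its center satisfies $A_W(E_i)\leq2R$, and hence $\varphi_n(E_i)\geq3\epsilon/4$.

By \eqref{eq:snc}, either $v$ is a divisor on $W_n$, or $a_n(v)=0$. In the second case $v$ is monomial along a stratum of $\sum E_i$, with weights of sum at most $2R$. So there is a bounded model $W'\to W_n$ on which all special valuations are divisors, and $\deg\bB_{W'}\lesssim1$.

Let $v\notin\D(W')$. If $A_W(v)>2R$, then $A_W(v)\leq2R(\bN(v)+y(v))$ by \eqref{eq:R}. Otherwise $\bN(v)\geq\epsilon/4$. In both cases $A_{W'}(v)\leq A_W(v)\lesssim\bN(v)+y(v)$. Summing against $\alpha$ and using \eqref{eq:base} shows that $W'$ is the required model.
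\end{proof}

\section{Points of small displacement}\label{sec:min}

In this section and the next, $X$ is smooth and rationally connected, and $f\in\Bir(X)$ is primitive and has a half-orbit. We put $\ell_n=f^n\ell$ and $\OO=\{\ell_n\mid n\in\Z\}$.

\subsection{Bounded models}

\begin{proposition}\label{prop:model}
For every $\alpha\in\Min_C(f)$ there are an $r$-bounded model $(W,H_W)$ and an $s>0$ such that $f^*H_W\preceq rH_W$ and
\[
D\cdot\alpha\asymp s\,D\cdot H_W^{d-1}\qquad\text{for all nef }D.
\]
The number $r$ and the implied constants depend only on $d$ and $C$.
\end{proposition}

\begin{proof}
Let $L$ be given by Lemma~\ref{lem:max} on a smooth model $Y$. By \eqref{eq:displ}, $(f^{\pm1})^*L\preceq2^{d+1}e^CL$. Rescale $L$ so that $K_Y+L$ is pseudo-effective and $K_Y+L/2$ is not. The $(K_Y+L/2)$-minimal model program ends with a Mori fiber space, whose fibers provide a curve $\beta$ with $L\cdot\beta\leq4d$.

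The curves $\beta,f\beta,\dots,f^d\beta$ have bounded degree for $L$. Let $K_i$ be the field of functions that are constant on $\beta,\dots,f^i\beta$. These fields are algebraically closed in $K$, they decrease, and $K_0\neq K$. So $K_i=K_{i+1}$ for some $i<d$. Then $f^*K_i\subset K_i$, and $K_i=k$ by primitivity.

Let $B\sim_\Q L$ be a smooth divisor on $Y$ with coefficient at most $1/4$, and let $\bB$ be the b-divisor of its strict transforms. We have $\bB\leq B$ and $\bK\cdot\gamma<0$ for every curve $\gamma$. So Theorem~\ref{thm:bounded} applies to $\bB$, with a bounded constant $r$. Let $J-d-1$ be an upper bound for the Picard ranks of $r$-bounded models. Applying the theorem to $\alpha'=\sum_{|i|\leq J}f^i\alpha$ and $\tau=L\cdot\alpha'$, we obtain $(W,H_W)$ with
\begin{equation}\label{eq:small}
\sum_{v\notin\D(W)}\alpha'(v)\lesssim L\cdot\alpha .
\end{equation}
For $v\notin\D(Y)$ we have $v(B)\leq A_Y(v)-1-v(B)$. This means $B\leq\bB+(\bK+\bB)-(K_Y+B)$. Taking traces on $W$ gives $L\cdot H_W^{d-1}\lesssim1$.

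We now use a half-orbit. It contains a valuation $w\notin\D(W)$ that is preceded or followed by $J$ consecutive elements $w_1,\dots,w_J$ of $\D(W)$, and $\alpha(w_i)\leq\alpha'(w)$. The Picard group of $W$ is finitely generated. So there are $d+1$ functions, multiplicatively independent modulo $k^*$, whose divisors on $W$ are supported on the $w_i$. Lemma~\ref{lem:jou} and \eqref{eq:small} give a $b\in K\setminus k$ with $D_b\cdot\alpha\lesssim L\cdot\alpha$.

By the choice of $L$, we have $(f^i)^*D_b\preceq cL$ for $0\leq i<d$. The product of these $d$ divisors is a positive integer, because $f$ is primitive. Hence $L^d\gtrsim1$. Together with $L\cdot H_W^{d-1}\lesssim1$, two applications of \eqref{eq:siu} give $c^{-1}H_W\preceq L\preceq cH_W$. The proposition follows from \eqref{eq:siu} and Lemma~\ref{lem:max}, with $s=L\cdot\alpha$.
\end{proof}

\subsection{Semilinear centralizers}
The following lemma develops the argument used for centralizers in \cite{LU}, which relies on invariant hypersurfaces as in \cite{Can}. We need it for transformations that act nontrivially on the ground field. Its proof uses of $X$ only that it is smooth and projective with finitely generated Picard group.

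\begin{lemma}\label{lem:cent}
There is a constant $c$ such that, for every semilinear transformation $\sigma$ commuting with $f$, we have $c^{-1}H\preceq(\sigma f^n)^*H\preceq cH$ for some $n\in\Z$.
\end{lemma}

\begin{proof}
We begin with two observations on an arbitrary semilinear $\sigma$.

(a) \emph{If $\sigma$ preserves each of infinitely many disjoint nonempty finite subsets of $\D$, then $\sigma^*a\in k^*a$ for some $a\in K\setminus k$.} Indeed, regard these subsets as reduced divisors. There is a function $a$ whose divisor is a nonzero combination of them and such that $v(a)=0$ on the finite set $\sigma\D\setminus\D$. Then $\sigma^*a$ and $a$ have the same divisor.

(b) \emph{If $\sigma^*$ preserves a finitely generated $k$-subalgebra of $K$ of dimension $d$, then $\sigma$ preserves a subset of $\V$ that differs from $\D$ by a finite set.} It suffices to take the prime divisors of the normalization of this algebra in $K$.

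By (a) and primitivity, only finitely many elements of $\D$ are $f$-periodic. Hence all but finitely many elements of $\D$ belong to full orbits or half-orbits. Let $M$ be the group of all $a\in K^*$ with $v(a)=0$ on every full orbit, and let $M_0\subset M$ consist of those for which this also holds on every half-orbit.

The group $M_0/k^*$ is finitely generated and $f$-invariant. If it were nontrivial, $k[M_0]$ would have dimension $d$ by primitivity, and (b) would contradict the existence of a half-orbit. So $M_0=k^*$. On the other hand $M\neq k^*$, since a half-orbit contains infinitely many divisors of $X$ and the full orbits contain only finitely many valuations outside $\D$. Fix $a_0\in M\setminus k^*$.

The semilinear centralizer of $f$ preserves $M$ and permutes the finitely many half-orbits. It is enough to treat a subgroup of finite index, so assume that $\sigma$ acts on each half-orbit by a shift. After composing with a power of $f$, it fixes one half-orbit pointwise.

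By (a), $\sigma^*a\in k^*a$ for some nonconstant $a$, and the same then holds for all $(f^i)^*a$. By (b), all the shifts are zero. Therefore $\sigma^*a_0/a_0\in M_0=k^*$. So $\sigma$ fixes the nef and big divisor $\sum_{i=0}^{d-1}(f^i)^*D_{a_0}$, which does not depend on $\sigma$.
\end{proof}

\subsection{Recurrence of models}

\begin{proof}[Proof of Theorem~\ref{thm:min}]
We may assume that $\ell\in\Min_C(f)$. Suppose that the distance to $\OO$ is unbounded on $\Min_C(f)$. For every $N$ there is then an $\alpha\in\Min_C(f)$ with $N\leq\dist(\ell,\alpha)\leq\dist(\OO,\alpha)+1$. For $0\leq i\leq N$, let $\alpha_i\in\Min_{2C}(f)$ be the point of $[\ell,\alpha]$ at distance $i$ from $\ell$. The triangle inequality gives $\dist(\alpha_i,f^n\alpha_j)\geq|i-j|-1$ for all $n\in\Z$.

Let $(W_i,H_i)$ be the model attached to $\alpha_i$ by Proposition~\ref{prop:model}. For nef divisors put $\langle D,D'\rangle=(D\cdot D'^{d-1})(D'\cdot D^{d-1})$. With constants independent of $N$, $i$, $j$ and $n$, we obtain
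\begin{equation}\label{eq:far}
\langle H_i,H_j\rangle\lesssim e^{|i-j|}\lesssim\langle H_i,(f^n)^*H_j\rangle .
\end{equation}
Embed $W_i$ in $\PP^{2d+1}$ by sections of $H_i$. The variety $W_i$ and the graph of $f$ on it have bounded degree. They define a $k$-point $z_{N,i}$ of a fixed parameter scheme $\mathcal M$ of finite type over $\Q$.

The \emph{density} of a closed subset $Z\subset\mathcal M$ is $\limsup_N\frac1N|\{i\mid z_{N,i}\in Z\}|$. Let $Z$ be minimal among the closed subsets of positive density. It is irreducible, and its proper closed subsets have density zero. By the pigeonhole principle, there are arbitrarily large $q$ such that the indices $i$ with $z_{N,i}\in Z$ and $z_{N,i+q}\in Z$ have positive density.

Fix such a $q$. Since $Z$ has only countably many closed subsets, there is a sequence of pairs $(z_{N,i},z_{N,i+q})$ in $Z$ whose two terms eventually leave every proper closed subset. Let $\tilde k$ be the ultrapower of $k$ for a fixed nonprincipal ultrafilter. The sequence defines points $z,z'\in\mathcal M(\tilde k)$, both lying over the generic point of $Z$.

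Let $(\tilde W,\tilde H,\tilde f)$ be the polarized variety and the transformation given by $z$. Statements about varieties and maps of bounded degree pass to the ultrapower and back. So $\tilde W$ is smooth with $h^1(\mathcal O_{\tilde W})=0$. For each $n$, the maps $\tilde f^n$ and $\tilde f^{-n}$ together contract at least $n$ divisors, so $\tilde f$ has a half-orbit. A nonconstant $a$ with $a,\dots,(\tilde f^{d-1})^*a$ algebraically dependent would give such a function for $f$, so $\tilde f$ is primitive. Thus Lemma~\ref{lem:cent} applies to $\tilde f$. Its constant does not depend on $q$, because $z$ is determined by $Z$ up to an automorphism of $\tilde k$.

By \eqref{eq:far}, the maps $W_i\dashrightarrow W_{i+q}$ have bounded degree. They define a birational conjugacy between the transformations given by $z$ and $z'$. Composing it with an automorphism of $\tilde k$ that takes $z'$ to $z$, we obtain a semilinear $\sigma$ commuting with $\tilde f$. Again by \eqref{eq:far}, $\langle\tilde H,(\sigma\tilde f^n)^*\tilde H\rangle\gtrsim e^q$ for all $n$. For large $q$ this contradicts Lemma~\ref{lem:cent}.
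\end{proof}

\section{Degree growth and hyperbolicity}\label{sec:hyp}

Put $\lambda=\lambda_1(f)$ and $\lambda'=\lambda_1(f^{-1})$. Constants may now depend on $f$, $H$ and $\ell$.

\subsection{Degree growth}

\begin{proof}[Proof of Theorem~\ref{thm:growth}]
Let $\lambda<\mu<\lambda+1$. By \eqref{eq:ell}, there is an $N$ with $\mu^{-N-1}\ell_{N+1}\leq\ell$. Then $\alpha=\sum_{n=0}^N\mu^{-n}\ell_n$ satisfies
\[
f\alpha\leq\mu\alpha\qquad\text{and}\qquad\alpha\leq\ell+\mu^{-1}f\alpha\lesssim f\alpha .
\]
By Theorem~\ref{thm:min}, $\alpha\asymp s\ell_j$ for some $s$ and $j$, with constants independent of $\mu$. So $\ell_{j+n}\lesssim\mu^n\ell_j$, that is, $\deg(f^n)\lesssim\mu^n$. Letting $\mu$ tend to $\lambda$ gives the upper bound in (1). The lower bound holds for every map, by submultiplicativity. The degrees are unbounded, since $f^n$ and $f^{-n}$ together contract at least $n$ divisors. Hence $\lambda>1$. The same applies to $f^{-1}$.

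For (2) we prove more generally that for every big $\gamma$ there are $s>0$ and $j(\gamma)\in\Z$ with
\begin{equation}\label{eq:profile}
H\cdot f^n\gamma\asymp s\deg(f^{n+j(\gamma)})\qquad\text{for all }n\in\Z,
\end{equation}
with constants independent of $\gamma$. Choose $q$ such that $2(f^{\pm1})^*H\preceq qH$, and put $\alpha=\sum_{|i|\leq N}q^{-|i|}f^i\gamma$. For large $N$ we have $q^{-N}f^{\pm(N+1)}\gamma\leq\gamma$, and then $f^{\pm1}\alpha\leq(q+1)\alpha$. Theorem~\ref{thm:min} gives $\alpha\asymp s\ell_j$. Since $H\cdot f^n\gamma\leq H\cdot f^n\alpha\leq3H\cdot f^n\gamma$, this proves \eqref{eq:profile}. Part (2) is the case $\gamma=g\ell$.

Finally, if $\deg(g^{-1}fg)\leq R$, then $g\ell\in\Min_C(f)$ for a $C$ depending only on $R$. Theorem~\ref{thm:min} gives (3).
\end{proof}

\subsection{Contraction}
The assumption \eqref{eq:gap} enters through the following inequality.

\begin{lemma}\label{lem:angle}
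Let $A\preceq M$ be nef divisors with $M$ big. Then
\[
(\deg A)\,M\preceq2^{d-1}\bigl((\deg M)\,A+(M^2\cdot H^{d-2})\,H\bigr).
\]
\end{lemma}

\begin{proof}
We may assume $\deg M=1$. Put $t=M^2\cdot H^{d-2}$ and $L=A+tH$. Log-concavity gives $M^{i+1}\cdot H^{d-1-i}\leq t^i$, so $M\cdot L^{d-1}\leq(2t)^{d-1}$. Moreover $L^d\geq d\,t^{d-1}\deg A$. Now apply \eqref{eq:siu}.
\end{proof}

\begin{proposition}\label{prop:pass}
Assume \eqref{eq:gap}. There are $N$ and $c$ such that, if $j(\gamma)\leq n-N$ and $j(\gamma')\geq n+N$, then $[\gamma,\gamma']$ passes within distance $c$ of $\ell_n$. The orbit $\OO$ is strongly contracting.
\end{proposition}

\begin{proof}
We may assume $n=0$ and $H\cdot\gamma=H\cdot\gamma'=1$. The constants below do not depend on $N$.

Consider $\alpha=\lambda^{-N}\ell_N+\lambda'^{-N}\ell_{-N}$. By \eqref{eq:displ} and Theorem~\ref{thm:min}, $\alpha\asymp s\ell_j$ for some $s$ and $j$. Theorem~\ref{thm:growth}(1) gives $H\cdot f^i\alpha\asymp\deg(f^i)$ for all $i\in\Z$. Taking $i=0$ and $i=-j$ shows that $j$ is bounded and $s\asymp1$. So $\alpha\asymp\ell$.

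Let $D\preceq H$ be nef with $\deg D\asymp1$. Apply Lemma~\ref{lem:angle} to $(f^N)^*D\preceq(f^N)^*H$ and intersect with $f^{-N}\gamma'$. By \eqref{eq:profile} we have $H\cdot f^{-N}\gamma'\asymp\lambda^{-N}$, and we get
\[
\lambda^{-N}D\cdot\ell_N\lesssim D\cdot\gamma'+\lambda^{-2N}\deg_2(f^N).
\]
Adding the corresponding inequality for $f^{-1}$ and $\gamma$ yields
\[
1\lesssim D\cdot\alpha\lesssim D\cdot(\gamma+\gamma')+\lambda^{-2N}\deg_2(f^N)+\lambda'^{-2N}\deg_2(f^{-N}).
\]
By \eqref{eq:gap}, the last two terms tend to zero. For large $N$ we conclude that $\gamma+\gamma'\gtrsim\ell$. The reverse inequality holds by \eqref{eq:ell}. This proves the first claim.

We have $\dist(\ell_i,\ell_j)=|i-j|\log(\lambda\lambda')+O(1)$. If $|j(\gamma)-j(\gamma')|\geq2N$, the first claim therefore implies
\[
\dist(\gamma,\gamma')\geq\dist(\gamma,\OO)+|j(\gamma)-j(\gamma')|\log(\lambda\lambda')-O(1).
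\]
So $|j(\gamma)-j(\gamma')|$ is bounded whenever $\dist(\gamma,\gamma')\leq\dist(\gamma,\OO)$. Since we may take $j(\ell_n)=n$, this shows first that the points of $\OO$ nearest to $\gamma$ are at bounded distance from $\ell_{j(\gamma)}$, and then that $\OO$ is strongly contracting.
\end{proof}

\subsection{Weak proper discontinuity}
We use the Zariski topology on $\Bir(X)$. The degree is lower semicontinuous in families, the transformations of bounded degree are parametrized by a scheme of finite type, and a closed connected subgroup of bounded degree is an algebraic group (see \cite{RUS}).

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:growth}, $f$ is loxodromic on $\HH(X)$. In view of Proposition~\ref{prop:pass} and Theorem~\ref{thm:bbf}, it remains to show that $f$ is WPD. Consider the group
\[
E=\{g\in\Bir(X)\mid\textstyle\sup_n\dist(\ell_n,g\ell_n)<\infty\},
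\]
which contains $f$. We claim that every irreducible algebraic family in $E$ is constant.

Let $g\in E$. For large $n$, the segment $g[\ell_{-n},\ell_n]$ passes at uniformly bounded distance from $\ell$, by Proposition~\ref{prop:pass}. It also lies in a uniform neighborhood of $g\OO$, by Theorem~\ref{thm:min}. So $\deg(gf^i)\leq c$ for some $i$, with $c$ independent of $g$.

In an irreducible family only finitely many $i$ occur, and each condition is closed. So a single $i$ works for the whole family. If the family contains the identity, this $i$ is uniformly bounded. Hence the irreducible families in $E$ through the identity have uniformly bounded degree. Their union is a group, whose closure is a connected algebraic group $G$ normalized by $f$.

Suppose that $G$ is nontrivial. Its field of invariants is preserved by $f$, so it equals $k$. By the theorems of Weil and Rosenlicht, $X$ is birational to a homogeneous space of $G$. On this space the exceptional loci of $f^{\pm1}$ are $G$-invariant and thus empty. This contradicts the assumption that $f$ is not pseudo-regularizable, and the claim follows.

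Now fix $R$, and suppose that $g$ moves $\ell_{-n}$ and $\ell_n$ by at most $R$. By \eqref{eq:displ}, it moves every point of $[\ell_{-n},\ell_n]$ by at most $2R$. By Proposition~\ref{prop:pass}, $\deg(f^{-i}gf^i)\leq R'$ for $|i|\leq n-N$, where $R'$ does not depend on $g$ or $n$. These conditions define a decreasing sequence of closed subsets of a scheme of finite type. For large $n$ the sequence is stationary, so it parametrizes elements of $E$. By the claim there are finitely many of them. Thus $f$ is WPD.
\end{proof}

\section{Further remarks and open questions}\label{sec:remarks}

\subsection{Examples}
Let $k=\mathbb C$. If a birational transformation preserves a fibration, the product formula \cite{DN} splits the ratios $\lambda_p/\lambda_{p-1}$, $1\leq p\leq d$, into two nonempty families, each with product $1$. On a threefold, Theorem~\ref{thm:main} therefore applies to every loxodromic isometry $f$ of $\mathcal C^0(X)$ with $\lambda_2\notin\{\lambda_1^{1/2},\lambda_1,\lambda_1^2\}$.

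Here are examples in every dimension. Let $g$ be the monomial transformation of $\PP^d$ attached to a large power of a totally real Pisot unit of degree $d$. The ratios above are the absolute values of its conjugates \cite{FW}, and they are distinct. So $g$ is primitive and $\deg_2(g^{\pm1})<\deg(g^{\pm1})^2$. We claim that $f=Ag$ satisfies the assumptions of Theorem~\ref{thm:main} for very general $A\in\mathrm{PGL}_{d+1}(\mathbb C)$.

An invariant subfield of the generic member would specialize to an invariant subfield of $g$ of the same transcendence degree, so $f$ is primitive. If $A$ has positive entries, $f$ preserves the positive orthant and sends points of each contracted hyperplane into it. These hyperplanes then stay contracted and never fall into the indeterminacy locus, so $\deg(f^n)=\deg(g)^n$. If $A^{-1}$ has positive entries, then in the same way $\deg(f^{-n})=\deg(g^{-1})^n$, and no $f^{-n}$ contracts a coordinate hyperplane. Both sets of matrices are Zariski dense, so all these properties hold for very general $A$. They give a half-orbit and \eqref{eq:gap}.

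\subsection{On the assumptions}
A loxodromic WPD element has a virtually cyclic centralizer. For $d\geq3$, the transformation $g$ above is primitive and satisfies \eqref{eq:gap}, but its centralizer contains $\Z^{d-1}$. The product $f\times f^2$ is not pseudo-regularizable and satisfies \eqref{eq:gap}, but its centralizer contains $\Z^2$. So the first two assumptions of Theorem~\ref{thm:main} are both needed.

We used \eqref{eq:gap} only through Proposition~\ref{prop:pass}, and we do not know how to avoid it.

\begin{question}
Does Theorem~\ref{thm:main} hold without \eqref{eq:gap} if all positive powers of $f$ are primitive?
\end{question}

Corollary~\ref{cor:main} restricts the simple subgroups of $\Bir(X)$. It says nothing about groups all of whose elements are pseudo-regularizable or preserve a fibration, and it leaves the following question open.

\begin{question}
Is every finitely generated simple subgroup of $\Bir(X)$ finite?
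\end{question}

\end{document}
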